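\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}

\title{Gaussian concentration in the single ring theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A=UTV$, where $U,V$ are independent Haar unitary matrices of size $n$
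and $T$ is an arbitrary deterministic matrix. We prove that every linear
statistic $\sum_j f(\lambda_j)$ of the eigenvalues of $A$ is sub-Gaussian,
with variance proxy a universal multiple of $\int|\nabla f|^2$. The bound
involves neither $n$ nor $T$. It yields a single ring theorem with no
hypotheses: on the Riemann sphere, the Wasserstein distance between the
empirical measure and the single ring law exceeds $t\ge Cn^{-1/2}$ with
probability at most $e^{-cn^2t^2}$. It also yields a local law with error
of order one and Gaussian tails, at every point and on every scale. For the
number of eigenvalues in a disc we obtain the upper bounds in all three
regimes of the Jancovici--Lebowitz--Manificat law.
\end{abstract}

\section{The problem}
Let $T=\diag(s_1,\dots,s_n)$ with $s_i\ge0$, and let $U,V$ be independent
and Haar distributed on the unitary group. Then $A=UTV$ is a uniformly
chosen matrix with singular values $s_i$. Denote its eigenvalues by
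$\lambda_1,\dots,\lambda_n$, and put $L_A=\frac1n\sum\delta_{\lambda_j}$ and
$L_T=\frac1n\sum\delta_{s_i}$.

Guionnet, Krishnapur and Zeitouni \cite{GKZ} proved the single ring theorem
predicted by Feinberg and Zee \cite{FZ}: if $L_T$ converges as
$n\to\infty$, then $L_A$ converges in probability to a measure supported on
one annulus. They assumed a bound on $\|T\|$, an estimate on the least
singular value of $z-A$, and a bound on the Stieltjes transform of $L_T$
near the real axis. They also asked, in their third question, whether $L_A$
is concentrated when $n$ and $T$ are fixed. We split that question in two.
\begin{enumerate}
\item For finite $n$, how far is $L_A$ from the single ring law attached to
$T$, and how unlikely is a larger deviation?
\item Which properties of $T$ does the answer depend on?
\end{enumerate}
We show that the deviations obey the same bounds as those of a Gaussian free
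field, up to a universal constant, and that no property of $T$ is needed.

The hypotheses of \cite{GKZ} have been weakened several times. Rudelson and
Vershynin \cite{RV} removed the one on the least singular value. The one on
the Stieltjes transform was relaxed by Basak and Dembo \cite{BD}, removed in
the interior of the ring in \cite{BES}, and removed altogether by Ho and
Zhong \cite{HZ}. On the quantitative side, Benaych-Georges \cite{BG} proved
a local law on a logarithmic scale, and the fluctuations of analytic test
functions were found in \cite{BGR}. The strongest estimate is the local law
of Bao, Erd\H{o}s and Schnelli \cite{BES}. For bounded $T$, and for $f$
supported strictly inside the ring on a scale at least $n^{-1/2+\epsilon}$,
it determines $\sum f(\lambda_j)$ up to $n^\epsilon\|\Delta f\|_1$, outside
an event of probability $n^{-D}$ for any $D$. Unlike the results below, it
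covers orthogonal matrices as well.

Bounds of the kind we prove are known for some determinantal models. For
$T=I$, the Laplace transform of a linear statistic is a Toeplitz
determinant, which is bounded by its limit in the strong Szeg\H{o} theorem;
see \cite{Joh}. Berman \cite{Ber} proved an analogous inequality for the
spherical ensemble. For Coulomb gases with a regular potential, Wasserstein
concentration at speed $n^2$ holds beyond the distance $\sqrt{\log n/n}$
\cite{CHM}, and the rate $n^{-1/2}$ is known for the Ginibre ensemble
\cite{Jal}. For general $T$ the eigenvalues of $A$ belong to neither class:
the product of their moduli, for one, is deterministic.

\section{Concentration of the spectral measure}
For a probability measure $\Theta$ on $[0,\infty)$ and $0<p<1$, set
\begin{equation}\label{eq-ring}
u(p)=\inf\Big\{u>0:\int\frac{u}{u+s^2}\,d\Theta(s)\ge p\Big\},\qquad
r(p)^2=\frac{1-p}{p}\,u(p).
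\end{equation}
Let $\mu_\Theta$ be the law of $r(p)e^{\ii\theta}$, where $p$ and $\theta$
are independent and uniform. This is the single ring law, that is, the Brown
measure computed in \cite{HL,HS}. When $u=u(p)>0$ we have
$r(p)^2=(\int(u+s^2)^{-1}d\Theta)^{-1}-u$, which is nondecreasing in $u$ by
the Cauchy--Schwarz inequality. The support of $\mu_\Theta$ is therefore the
ring with radii $(\int s^{-2}d\Theta)^{-1/2}$ and $(\int s^2d\Theta)^{1/2}$,
the second of which may be infinite. If $\Theta_n\to\Theta$ weakly, the
corresponding functions $u(\cdot)$ converge almost everywhere, so
$\Theta\mapsto\mu_\Theta$ is weakly continuous. We write $\mu_T$ for
$\mu_{L_T}$.

Let $m$ be Lebesgue measure on $\C$. Let $\DD$ be the set of bounded
continuous $f:\C\to\R$ whose distributional gradient lies in $L^2(m)$, and
put
$$\En(f)=\frac1{4\pi}\int|\nabla f|^2dm,\qquad
X_f=\sum_{j=1}^nf(\lambda_j)-E\sum_{j=1}^nf(\lambda_j).$$
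Our main result is the following.

\begin{theorem}\label{main}
There is a universal constant $C_1$ such that, for every $n$ and every $T$,
the following hold.
\begin{itemize}
\item[a.] For all $f\in\DD$,
$$E\exp(X_f)\le\exp\big(C_1\En(f)\big).$$
\item[b.] For all $f$ of class $C^2$ on the Riemann sphere,
$$\Big|E\sum_jf(\lambda_j)-n\int f\,d\mu_T\Big|\le5\,\|\Delta f\|_1 .$$
\end{itemize}
\end{theorem}

Both $\En(f)$ and $\|\Delta f\|_1$ are invariant under translations and
dilations. Hence, if $f\in C^2_c(\C)$ and $F(z)=f((z-z_0)/\delta)$, then
\begin{equation}\label{eq-local}
P\Big(\Big|\sum_jF(\lambda_j)-n\int F\,d\mu_T\Big|>5\|\Delta f\|_1+t\Big)
\le2\exp\Big(-\frac{t^2}{4C_1\En(f)}\Big)
\end{equation}
for all $n$, $T$, $z_0\in\C$ and $\delta,t>0$. Compared with \cite{BES}, the
factor $n^\epsilon$ has disappeared, the tail is Gaussian, the edges and the
origin are included, and $T$ is arbitrary.

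\begin{remark}
For no $f\in C_c^\infty(\C)$ can $\En(f)$ be replaced by a quantity of
smaller order. Let $n=2k+1$ and let $T$ be a large multiple of a projection
of rank $k$. The nonzero eigenvalues then form a normal matrix ensemble
\cite{ZS}, and by \cite{AHM} the variable $X_f$ is asymptotically Gaussian
with variance $\En(f)$, as it is for the Ginibre ensemble \cite{RiV}.
\end{remark}

Let $W_1$ be the Wasserstein distance for the round metric on the Riemann
sphere. The next theorem removes all three technical hypotheses from
\cite[Theorem 1]{GKZ} and makes the convergence quantitative.

\begin{theorem}\label{thm-W}
There are universal constants $C,c>0$ such that, for all $n$ and $T$,
$$P\big(W_1(L_A,\mu_T)\ge t\big)\le e^{-cn^2t^2}\qquad
\mbox{whenever } t\ge Cn^{-1/2}.$$
In particular, if $L_{T_n}$ converges weakly to a probability measure
$\Theta$ on $[0,\infty)$, then $L_{A_n}$ converges weakly to $\mu_\Theta$
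almost surely.
\end{theorem}

The rate $n^{-1/2}$ is optimal, since no measure with $n$ atoms approximates
a bounded density at a better rate. A random $T$ independent of $(U,V)$ is
handled by conditioning.

The method also applies to indicator functions. Write $N(B)$ for the number
of eigenvalues in $B$.

\begin{proposition}\label{prop-count}
Suppose that $\mu_T\le Km$. Let $B$ be any disc, of radius $R/\sqrt{Kn}$
with $R\ge1$. Then, with a universal $c>0$,
$$P\big(|N(B)-EN(B)|\ge s\big)\le2e^{-c\psi(s)},\qquad
\psi(s)=\begin{cases}s^2/R,&0\le s\le R,\\
s^3/R^2,&R\le s\le R^2,\\
s^2\log(es/R^2),&s\ge R^2.\end{cases}$$
\end{proposition}

These are the exponents predicted for the two-dimensional plasma by
Jancovici, Lebowitz and Manificat \cite{JLM}. We prove only the upper
bounds. They imply the perimeter bound $\Var N(B)\le CR$.

For $T=I$, and for the Gaussian free field, part a of Theorem \ref{main}
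holds with the constant $1/2$. One might hope for that constant in general,
and for an extension to the orthogonal group. Both statements are false.

\begin{proposition}\label{prop-sharp}
Any constant for which Theorem \ref{main} holds satisfies $C_1\ge1$. If
$U,V$ are Haar distributed on $O(n)$, part a fails for every constant.
\end{proposition}

We do not know whether $C_1=1$ is admissible, nor whether part a holds on
$SO(n)$.

\subsection{Background and description of the proof}
The proofs in \cite{GKZ,BES,HZ} pass through the singular values of $z-A$.
We work with the eigenvalues themselves, in four steps.
\begin{enumerate}
\item Given their moduli, the eigenvalues form a Coulomb gas with one charge
on each of $n$ concentric circles. The moduli are distributed like the
diagonal of the Cholesky factor of $A^*A$. This description is essentially
due to Kieburg and K\"osters \cite{KK}, and extends an observation of
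Kostlan \cite{Kos}. It lets us treat separately the radial functions and the
functions with zero circular averages.
\item For functions of the second kind, we extend Szeg\H{o}'s inequality,
with its sharp constant, from the circle to every rotation invariant weight.
This settles the determinantal gas in which the charges may change circles.
\item Conditioning that gas to have one charge per circle costs a factor
exponential in $n$, which we cannot afford. Instead, Hadamard's inequality
bounds the Laplace transform by a ratio of two permanents. We estimate the
ratio by showing that a weighted random permutation is dominated, at a
constant cost per entry, by independent choices. This is the main step.
\item For radial functions, the FKG inequality on the Gelfand--Tsetlin
polytope shows that the Cholesky pivots are negatively dependent. This
leaves a one-dimensional problem.
\end{enumerate}
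Steps 2 and 3 occupy Section \ref{sec-aux}, and steps 1 and 4 occupy Section
\ref{sec-mod}.

\subsection*{Notation}
The letters $C,c$ stand for positive universal constants, not necessarily
the same at each occurrence. We use the coordinates $z=e^{y/2+\ii\theta}$.
The average over $\theta$ is written $\av{\cdot}$, and
$f_d(y)=\av{fe^{-\ii d\theta}}$. The operator
$\bar\partial=\partial_y+\frac\ii2\partial_\theta$ annihilates holomorphic
functions. For real $f$,
\begin{equation}\label{eq-energy}
\En(f)=\int\av{|\bar\partial f|^2}\,dy
=\sum_{d\in\Z}\int\Big(|f_d'|^2+\frac{d^2}4|f_d|^2\Big)dy .
\end{equation}
Multiply $f\in\DD$ by a cutoff $\chi(y/k)$ and mollify in $(y,\theta)$. This
gives functions in $C_c^\infty(\C\setminus\{0\})$ that converge to $f$
boundedly on $\C\setminus\{0\}$ and in energy, and it preserves the
condition $f_0=0$. We may therefore assume $f\in
C_c^\infty(\C\setminus\{0\})$ whenever no charge sits at the origin.

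\section{An auxiliary problem: charges on concentric circles}\label{sec-aux}
Fix real numbers $y_1,\dots,y_n$ and let $z_i=e^{y_i/2+\ii\theta_i}$. Let
$E_y$ denote expectation when $(\theta_1,\dots,\theta_n)$ has density
proportional to $\prod_{i<l}|z_i-z_l|^2$.

\begin{proposition}\label{prop-ang}
(i) If $f\in\DD$ and $f_0=0$, then
$E_y\exp\sum_if(z_i)\le\exp(C\En(f))$.

\noindent(ii) If $\phi_1,\dots,\phi_n$ are bounded functions of $\theta$
with $\av{\phi_i}=1$, then
$$\Big|E_y\prod_i\phi_i(\theta_i)\Big|
\le\exp\Big(C\sum_i\av{|\phi_i-1|^2}\Big).$$
\end{proposition}

By symmetry and continuity we assume that $y_1<\dots<y_n$. Throughout the
section, $f\in C_c^\infty(\C\setminus\{0\})$ is real and $f_0=0$.

\subsection{Szeg\H{o}'s inequality for radial weights}
We start with a lower bound on the energy of $k$ fermions, of a type
familiar from bosonization.

\begin{lemma}\label{lem-trace}
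Let $a(\theta)$ be a real trigonometric polynomial with $\av a=0$. Let $\Pi$
be the orthogonal projection onto a $k$-dimensional space of polynomials in
$e^{\ii\theta}$. Then
$$\tr\Pi(-\ii\partial_\theta+a)\ge\binom k2-\frac12\av{a^2}.$$
\end{lemma}
\begin{proof}
Write $a=\varphi'$ with $\varphi$ real and periodic, so that
$-\ii\partial_\theta+a=e^{-\ii\varphi}(-\ii\partial_\theta)e^{\ii\varphi}$.
The trace equals $\sum_{l\in\Z}l\,b_l$, where
$b_l=\|\Pi e^{-\ii\varphi}e^{\ii l\theta}\|^2$ and $\sum b_l=k$. Let $\xi$ be
an integer random variable whose probabilities are the squared moduli of the
Fourier coefficients of $e^{\ii\varphi}$. Then $E\xi=0$ and
$E\xi^2=\av{a^2}$. The range of $\Pi$ contains no negative frequency, so
$b_l\le P(\xi\le l)$. Hence
\begin{align*}
\sum_l(l-k)b_l&\ge-\sum_{l<k}(k-l)P(\xi\le l)\\
&\ge-\frac12E(k-\xi)(k-\xi+1)=-\frac{k(k+1)+\av{a^2}}2 .
\end{align*}
Adding $k^2$ gives the claim.
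\end{proof}

Let $\nu\neq0$ be a finite measure on $\R$ with compact support, and set
$\|v\|_\nu^2=\int\av{|v|^2}\,d\nu(y)$. Define
$$D_\nu(f)=\det\Big[\int\av{z^j\bar z^ke^f}\,d\nu\Big]_{j,k=1}^n,\qquad
\PP_f=e^f\cdot{\rm span}(z,z^2,\dots,z^n).$$

\begin{lemma}\label{lem-szego}
We have
\begin{equation}\label{eq-szego}
1\le D_\nu(f)/D_\nu(0)\le e^{\En(f)/2}.
\end{equation}
Consequently, with distances measured in $\|\cdot\|_\nu$,
\begin{equation}\label{eq-dist}
\sum_{j=1}^n\dist\big(z^j/\|z^j\|_\nu,\ \PP_f\big)^2\le2\En(f).
\end{equation}
\end{lemma}
\begin{proof}
By Andr\'eief's identity, the ratio in \eqref{eq-szego} is the expectation
of $\exp\sum f(z_j)$ under a rotation invariant law. The exponent has mean
zero, so Jensen's inequality gives the lower bound.

For the upper bound, absorb a factor $e^y$ into $\nu$, so that the exponents
become $0,\dots,n-1$. By weak approximation we may take
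$\nu=\sum_{i=1}^Mc_i\delta_{t_i}$ with $c_i>0$, $t_1<\dots<t_M$, and $t_M$
to the right of the support of $f$. Fix $N\ge n$ and identify $\C^N$ with
the span of $1,e^{\ii\theta},\dots,e^{\ii(N-1)\theta}$. Let $S$ be
multiplication by $e^{\ii\theta}$ followed by truncation, let
$J=\diag(0,\dots,N-1)$, and put
$$H(y)=\exp\Big(\sum_{d=1}^{N-1}f_d(y)S^d\Big)e^{yJ/2}.$$
We have $e^f=|e^F|^2$ with $F=\sum_{d\ge1}f_de^{\ii d\theta}$. Applied to
the coefficients of a polynomial $p$, the matrix $H(y)$ returns the first
$N$ Fourier coefficients of $e^Fp(z)$. So $D_\nu(f)$ is the limit, as
$N\to\infty$, of the leading $n\times n$ minor of $\int H^*H\,d\nu$.

Since $[J,S^d]=dS^d$, we have $H'=(J/2+\alpha)H$, where
$\alpha=\sum_d\alpha_dS^d$ and $\alpha_d=f_d'-df_d/2$. Let
$\mathcal A(y)=\int_{-\infty}^y\sum_{d\ge1}|\alpha_d|^2$. By
\eqref{eq-energy}, $\mathcal A(\infty)=\En(f)/2$. For independent vectors
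$v_1,\dots,v_k$, the logarithmic derivative of the Gram determinant of
$Hv_1,\dots,Hv_k$ is $\tr\Pi(J+\alpha+\alpha^*)$, where $\Pi$ projects onto
their span. By Lemma \ref{lem-trace} this is at least
$\binom k2-\mathcal A'$. Write $\pi_k$ for the product of the $k$ largest
eigenvalues of a positive matrix. Then $g_i=H(t_{i-1})H(t_i)^{-1}$ satisfies
\begin{equation}\label{eq-gi}
\pi_k(g_i^*g_i)\le\exp\Big(-\binom k2(t_i-t_{i-1})
+\mathcal A(t_i)-\mathcal A(t_{i-1})\Big).
\end{equation}

Define $G_1=c_1I$ and $G_i=g_i^*G_{i-1}g_i+c_iI$, so that
$\int H^*H\,d\nu=H(t_M)^*G_MH(t_M)$. Let $G_i^0$ be the matrices obtained
for $f=0$. They are diagonal, with nonincreasing entries. We claim that
\begin{equation}\label{eq-major}
\pi_k(G_i)\le e^{\mathcal A(t_i)}\pi_k(G_i^0),\qquad1\le k\le N.
\end{equation}
This is clear for $i=1$. Assume it for $i-1$. By \eqref{eq-gi} and
$\pi_k(g^*Gg)\le\pi_k(g^*g)\pi_k(G)$, the bound \eqref{eq-major} holds with
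$G_i-c_iI$ and $G_i^0-c_iI$ in place of $G_i$ and $G_i^0$. In other words,
the logarithms of the eigenvalues of $G_i-c_iI$ are weakly majorized by
those of $G_i^0-c_iI$, once the largest of the latter is increased by
$\mathcal A(t_i)$. The increasing convex map $x\mapsto\log(e^x+c_i)$
preserves weak majorization. It is also $1$-Lipschitz, and \eqref{eq-major}
follows.

Finally, $H(t_M)=e^{t_MJ/2}$ is diagonal, and the leading $n\times n$ minor
of $G_M$ is at most $\pi_n(G_M)$, with equality when $f=0$. This proves
\eqref{eq-szego}.

Let $\rho_1,\dots,\rho_n$ be the cosines of the principal angles between
$\PP_0$ and $\PP_f$. The left side of \eqref{eq-dist} equals
$$\sum_k(1-\rho_k^2)\le-\log\prod_k\rho_k^2
=\log\frac{D_\nu(0)D_\nu(2f)}{D_\nu(f)^2}\le\frac12\En(2f)=2\En(f).
\qedhere$$
\end{proof}

\subsection{A weighted random permutation}
Let $S\subset\R$ be a set of $k$ elements. Give an ordering
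$(x_1,\dots,x_k)$ of $S$ the weight $\exp(-\sum_{j<l}(x_j-x_l)_+)$. Let
$Z(S)$ be the total weight, and let $(\xi_1,\dots,\xi_k)$ be an ordering
drawn with probability proportional to its weight. With $x^\uparrow$ the
increasing ordering, put
$\Gamma_p=\sum_{j\le p}(x_j-x_j^\uparrow)\ge0$. The weight can also be
written as
\begin{equation}\label{eq-weight}
\exp\Big(\sum_jj(x_j-x_j^\uparrow)\Big)=\exp\Big(-\sum_{p}\Gamma_p\Big).
\end{equation}
Inserting a new element $y$ after position $p$ multiplies the weight by
$e^{-\mathcal C_p}$, where
\begin{equation}\label{eq-insert}
\mathcal C_p(x,y)=\sum_{j\le p}(x_j-y)_++\sum_{j>p}(y-x_j)_+
=\mathcal C_p(x^\uparrow,y)+\Gamma_p .
\end{equation}

\begin{lemma}\label{lem-gap}
For all $S$ and $0\le p\le k$, we have $Ee^{-\Gamma_p}\ge c_0:=e^{-16}/8$.
\end{lemma}
\begin{proof}
We may assume $0<p<k$. Let $y\in S$ be a median of $\xi_p$, and let
$\Omega=\{\xi_p\le y\le\xi_{p+1}\}$. We show that
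$E[\Gamma_p\one_\Omega]\le2$ and $P(\Omega)\ge1/8$. The lemma then follows
from Jensen's inequality, applied conditionally on $\Omega$.

By \eqref{eq-weight}, exchanging the entries at positions $j<l$ multiplies
the weight by $e^{(l-j)(x_j-x_l)}$. Let $j<p$. Exchanging first the
positions $j+1,p$ and then the positions $j,j+1$, we get
\begin{align*}
E\big[(\xi_j-y)_+\one_{\xi_p\le y}\big]
&\le E\big[(\xi_j-y)_+\one_{\xi_{j+1}\le y}\big]
\le E\big[(e^{\xi_j-\xi_{j+1}}-1)\one_{\xi_{j+1}\le y<\xi_j}\big]\\
&=P(\xi_{j+1}>y)-P(\xi_j>y).
\end{align*}
The sum over $j<p$ telescopes and is at most $1$. By reflection,
$\sum_{j>p+1}E[(y-\xi_j)_+\one_{\xi_{p+1}\ge y}]\le1$. Since
$\Gamma_p\le\mathcal C_p(\xi,y)$, we obtain $E[\Gamma_p\one_\Omega]\le2$.

For the second claim we use the standard switching of matchings along an
alternating path. Write
$$P(\xi_p=a,\xi_{p+1}=b)=\mathcal K(a,b)\,e^{b}.$$
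Then $\mathcal K(a,b)$ is a constant times $e^{p(a+b)}$ times the total
weight of the matchings between $S\setminus\{a,b\}$ and the positions other
than $p,p+1$, where an edge $(x,j)$ has weight $e^{jx}$. For distinct
$a,b,a',b'$, superimpose a matching that omits $a,b$ and one that omits
$a',b'$. The alternating path starting at $a$ ends at $a'$ or at $b'$.
Switching the two matchings along this path is injective and preserves the
product of their weights. Therefore
$$\mathcal K(a,b)\mathcal K(a',b')\le
\mathcal K(a,a')\mathcal K(b,b')+\mathcal K(a,b')\mathcal K(b,a').$$
Take $a,b\le y<a',b'$, multiply by $e^{b+b'}$, use $e^{b+b'}\le e^{a'+b'}$
on the right, and sum. This gives
$$P(\xi_p,\xi_{p+1}\le y)\,P(\xi_p,\xi_{p+1}>y)\le2P(\Omega)^2 .$$
By an exchange, $P(\xi_{p+1}\le y\le\xi_p)\le P(\Omega)$. The two factors on
the left are thus at least $\frac12-P(\Omega)$ and $\frac12-2P(\Omega)$,
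which rules out $P(\Omega)<1/8$.
\end{proof}

Now take $S=\{y_1,\dots,y_n\}$. Let $\sigma(i)$ be the position of $y_i$ in
the random ordering, so that $P(\sigma)\propto\exp\sum_i\sigma(i)y_i$, and
let $q_{ij}=P(\sigma(i)=j)$. We compare $\sigma$ with an explicit matrix
$w$. Put
$$Q(y)=\frac y2+\sum_k(y-y_k)_+,\qquad
\kappa_j(y)=\exp\big(j(y-y_j)-Q(y)+Q(y_j)\big).$$
On $(y_l,y_{l+1})$ we have $(\log\kappa_j)'=j-l-\frac12$. So $\kappa_j$
increases up to $\kappa_j(y_j)=1$ and then decreases. Define
$$\gamma_{ij}=\exp\Big(-\sum_{l=\min(i,j)}^{\max(i,j)}|y_l-y_i|\Big),\qquad
K_i=\sum_j\gamma_{ij},$$
$$h_j=\sum_i\frac{\kappa_j(y_i)}{K_i},\qquad
w_{ij}=\frac{\kappa_j(y_i)}{K_ih_j}.$$
The columns of $w$ sum to $1$. Finally, let $\tau_j(y)$ be the sum of
$w_{ij}$ over those $i$ for which $y$ lies strictly between $y_i$ and $y_j$,
and let $\omega=\sum_j\tau_j$.

\begin{lemma}\label{lem-spread}
(i) $c\le h_j\le C$ and $\sum_jw_{ij}\le C$.

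\noindent(ii) For every $I\subset\{1,\dots,n\}$ and every injection
$\varsigma:I\to\{1,\dots,n\}$,
$$P(\sigma=\varsigma\mbox{ on }I)\le\prod_{i\in I}Cw_{i\varsigma(i)} .$$

\noindent(iii) For every $j$, we have $\tau_j\le C\kappa_j$ almost everywhere
and $\int\kappa_j\,\omega\,dy\le C$.
\end{lemma}
\begin{proof}
(i) Insert $y_i$ into an ordering of $S\setminus\{y_i\}$. By
\eqref{eq-insert}, $q_{ij}$ is proportional, as a function of $j$, to
$\gamma_{ij}Ee^{-\Gamma_{j-1}}$. Lemma \ref{lem-gap} gives
\begin{equation}\label{eq-q}
c_0\,\gamma_{ij}/K_i\le q_{ij}\le c_0^{-1}\gamma_{ij}/K_i .
\end{equation}
Let $j^*$ be $j$ moved one step towards $i$, with $j^*=i$ if $j=i$. From
$\kappa_{j+1}(y)/\kappa_j(y)=\exp(y-\frac12(y_j+y_{j+1}))$ we get
$\kappa_j(y_i)=(\gamma_{ij}\gamma_{ij^*})^{1/2}$, which lies between
$\gamma_{ij}$ and $\gamma_{ij^*}$. The matrix $q$ is doubly stochastic, so
$c_0\le h_j\le3/c_0$. Moreover
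\begin{equation}\label{eq-wq}
w_{ij}\le Cq_{ij^*},
\end{equation}
which bounds the row sums.

(ii) By \eqref{eq-weight}, the weight of $\sigma$ is
$\prod_i\kappa_{\sigma(i)}(y_i)$. Let $S'=\{y_i:i\notin I\}$, and let
$j_1<j_2<\cdots$ be the positions outside $\varsigma(I)$. If these positions
receive $S'$ in increasing order, the corresponding product of $\kappa$'s is
at most $1$. Any other ordering of $S'$ multiplies that product by
$\exp(-\sum_p(j_{p+1}-j_p)\Gamma_p)\le\exp(-\sum_p\Gamma_p)$. Hence
$$P(\sigma=\varsigma\mbox{ on }I)\le\frac{Z(S')}{Z(S)}
\prod_{i\in I}\kappa_{\varsigma(i)}(y_i),$$
and it is enough to prove that $Z(S)/Z(S')\ge\prod_{i\in I}cK_i$.

Add the elements $y_i$, $i\in I$, to $S'$ at independent uniform times in
$[0,1]$. By \eqref{eq-insert} and Lemma \ref{lem-gap}, adding $y_i$
multiplies $Z$ by at least $c_0(1+\Sigma_i)$, where $\Sigma_i$ is the sum of
$\gamma_{il}$ over the elements $y_l$ already present. (Absent elements can
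only lower the cost $\mathcal C_p(x^\uparrow,y_i)$.) Given that $y_i$ arrives
at time $v$, the other elements are present independently, each with
probability at least $v$. Since $1-t^\gamma\ge\gamma(1-t)$ for
$t,\gamma\in[0,1]$,
$$E\Big[\frac1{1+\Sigma_i}\,\Big|\,v\Big]=\int_0^1E[t^{\Sigma_i}\,|\,v]\,dt
\le\int_0^1e^{-v(K_i-1)(1-t)}dt\le\frac2{vK_i}.$$
By Jensen's inequality, $E\log(1+\Sigma_i)\ge\log(K_i/2)-1$. Summing over
$i\in I$ gives the required lower bound on $\log(Z(S)/Z(S'))$.

(iii) Let $y\in(y_l,y_{l+1})$. If $j\le l<i$, then
$\kappa_j(y_i)\le\kappa_j(y_{l+1})\kappa_{l+1}(y_i)
\le\kappa_j(y)\kappa_{l+1}(y_i)$, because $\kappa_j/\kappa_{l+1}$ is
decreasing. Thus $\tau_j(y)\le\kappa_j(y)h_{l+1}/h_j\le C\kappa_j(y)$. The
case $j>l$ is symmetric.

Next, $\sum_{j\le l<i}q_{ij}=\sum_{i\le l<j}q_{ij}$ since $q$ is doubly
stochastic. Fix $k\le l$. Using \eqref{eq-wq},
$$\omega(y)\le C\Big(1+\sum_{j\le l<i}q_{ij}\Big)
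\le C(l-k+1)+C\sum_{j\le k}\ \sum_{i:\,y_i>y}q_{ij}.$$
Here $(l-k+1)\kappa_k(y)\le-2\kappa_k'(y)$, so
$$\int_{y_k}^\infty\kappa_k\,\omega\,dy
\le C+C\sum_{j\le k<i}q_{ij}(y_i-y_k).$$
For $j\le k<i$ we have
$\gamma_{ij}\le\gamma_{i,k+1}e^{-(k+1-j)(y_i-y_k)}$. Summing the geometric
series gives $\sum_{j\le k}\gamma_{ij}(y_i-y_k)\le\gamma_{i,k+1}$. By
\eqref{eq-q}, the double sum above is at most $C\sum_iq_{i,k+1}\le C$. The
integral over $y<y_k$ is bounded in the same way.
\end{proof}

\subsection{Proof of Proposition \ref{prop-ang}}
We use the two measures
$$\nu_0=\sum_ic_i\delta_{y_i},\quad c_i=\frac{e^{-Q(y_i)}}{K_i},\qquad
\nu_1=\nu_0+e^{-Q(y)}\omega(y)\,dy .$$
Inner products $(\cdot,\cdot)$ and projections refer to $\|\cdot\|_{\nu_0}$.
Let $e_j=z^j/\|z^j\|_{\nu_0}$, so that
\begin{equation}\label{eq-ej}
|e_j|^2e^{-Q}=\kappa_j/h_j .
\end{equation}
Let $x_{ij}$ equal $c_i^{-1/2}e^{\ii j\theta}$ on the $i$th circle and $0$ on
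the others. The $x_{ij}$ are orthonormal, and
$e_j=\sum_i\sqrt{w_{ij}}\,x_{ij}$.

For functions $v_1,\dots,v_n$ on the circles, put
$$\Lambda(v)=\int\det[v_k(z_i)]\ \overline{\det[e_k(z_i)]}\
\prod_i\frac{c_i\,d\theta_i}{2\pi},\qquad
N_{ij}=\sum_k|(v_k,x_{ij})|^2 .$$
Then $E_y\prod_i\phi(z_i)=\Lambda(\phi e_1,\dots,\phi e_n)/\Lambda(e)$.
Expanding the second determinant,
$$\Lambda(v)=\sum_\sigma{\rm sgn}(\sigma)\,
\det\big[(v_k,x_{i\sigma(i)})\big]_{i,k}\prod_i\sqrt{w_{i\sigma(i)}} .$$
In particular $\Lambda(e)=\sum_\sigma\prod_iw_{i\sigma(i)}$, and the terms of
this sum are proportional to $P(\sigma)$. Apply Hadamard's inequality to
each determinant, and use $\sqrt{N/w}\le1+(N-w)_+/w$. Then expand the
product and apply Lemma \ref{lem-spread}(ii) to each term. The result is
\begin{equation}\label{eq-had}
\frac{|\Lambda(v)|}{\Lambda(e)}
\le E\prod_i\Big(1+\frac{(N_{i\sigma(i)}-w_{i\sigma(i)})_+}
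{w_{i\sigma(i)}}\Big)
\le\exp\Big(C\sum_{i,j=1}^n(N_{ij}-w_{ij})_+\Big).
\end{equation}

To prove (ii), take $v_k=\phi_ie_k$ on the $i$th circle. Then
$N_{ij}-w_{ij}=\sum_{k\ne j}w_{ik}|\hat\phi_i(j-k)|^2$. The sum of this over
$j$ is at most $C\av{|\phi_i-1|^2}$, by Lemma \ref{lem-spread}(i).

To prove (i), let $v_1,\dots,v_n$ be an orthonormal basis of $\PP_f$. The
Gram determinant of the functions $e^fe_k$ is $D_{\nu_0}(2f)/D_{\nu_0}(0)$.
So, by \eqref{eq-szego},
$$E_y\exp\sum_if(z_i)\le e^{\En(f)}\,|\Lambda(v)|/\Lambda(e).$$
By \eqref{eq-had}, it remains to show that
\begin{equation}\label{eq-goal}
\sum_{i,j}(N_{ij}-w_{ij})_+\le C\En(f).
\end{equation}

By \eqref{eq-ej} and Lemma \ref{lem-spread}, $\|e_j\|_{\nu_1}\le C$. Hence
\eqref{eq-dist}, applied to $\nu_1$, provides $u_j\in\PP_f$ such that the
errors $r_j=e_j-u_j$ satisfy
\begin{equation}\label{eq-r}
\sum_j\|r_j\|_{\nu_0}^2\le\sum_j\|r_j\|_{\nu_1}^2\le C\En(f).
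\end{equation}
Let $\beta_j(y)=\av{u_j/e_j}$ and $b_j=\sum_iw_{ij}\beta_j(y_i)$. Let
$\Pi_f$ be the projection onto $\PP_f$, and set
$x_{ij}^\perp=(1-\Pi_0)x_{ij}=x_{ij}-\sqrt{w_{ij}}\,e_j$. Then
$$N_{ij}=\|\Pi_fx_{ij}\|^2,\qquad \Pi_fe_j=u_j+\Pi_fr_j,\qquad
(u_j,x_{ij}^\perp)=\sqrt{w_{ij}}\,(\beta_j(y_i)-b_j).$$
It follows that
\begin{align*}
N_{ij}-w_{ij}&\le2\sqrt{w_{ij}}\,|(\Pi_fe_j,x_{ij}^\perp)|
+\|\Pi_fx_{ij}^\perp\|^2\\
&\le2w_{ij}|\beta_j(y_i)-b_j|+w_{ij}\|r_j\|^2+2\|\Pi_fx_{ij}^\perp\|^2 .
\end{align*}
The two projections have the same rank, so
$$\sum_{i,j}\|\Pi_fx_{ij}^\perp\|^2\le\tr\Pi_f(1-\Pi_0)=\tr\Pi_0(1-\Pi_f)
\le\sum_j\|r_j\|^2 .$$
In view of \eqref{eq-r}, only the terms involving $\beta_j$ are left. They
satisfy
$$\sum_iw_{ij}|\beta_j(y_i)-b_j|
\le2\sum_iw_{ij}|\beta_j(y_i)-\beta_j(y_j)|\le2\int\tau_j|\beta_j'|\,dy .$$
Now $u_j/e_j$ is $e^f$ times a holomorphic function, and
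$\av{\bar\partial f}=f_0'=0$. Therefore
$$\beta_j'=\av{\bar\partial f\cdot u_j/e_j}
=-\av{\bar\partial f\cdot r_j/e_j}.$$
This is the cancellation we need, since the right side is a product of two
factors each controlled by the energy. By the Cauchy--Schwarz inequality and
\eqref{eq-ej},
$$\sum_j\int\tau_j|\beta_j'|\,dy\le
\Big(\sum_j\|r_j\|^2_{\nu_1}\Big)^{1/2}
\Big(\int_{\omega>0}\av{|\bar\partial f|^2}
\sum_j\frac{h_j\tau_j^2}{\kappa_j\,\omega}\,dy\Big)^{1/2}.$$
The inner sum is at most $C\sum_j\tau_j/\omega=C$, by Lemma
\ref{lem-spread}. Together with \eqref{eq-r} and \eqref{eq-energy}, this
proves \eqref{eq-goal}. \qed

\section{Estimates for the moduli}\label{sec-mod}
In this section $T$ is invertible. Let $M_k$ be the upper left $k\times k$
block of $A^*A$, and put
$$S_0=0,\quad S_k=\log\det M_k,\qquad Y_{n+1-k}=S_k-S_{k-1},\qquad
m_j=EY_j .$$
The vector $Y$ is bounded and depends continuously on $T$.

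\begin{lemma}\label{lem-law}
For every bounded symmetric function $\Phi$,
$$E\,\Phi(\lambda_1,\dots,\lambda_n)=E\big[E_Y\Phi(z_1,\dots,z_n)\big].$$
\end{lemma}
\begin{proof}
First let the singular values be random, with a smooth density of compact
support in $(0,\infty)^n$. Then $A$ has a bi-unitarily invariant density
$\varphi$. Put $h(z)=\int\varphi(\diag(z)+N)\,dN$, where $N$ ranges over the
strictly upper triangular matrices. The function $h$ is symmetric and
depends only on the moduli, and by the Schur decomposition the eigenvalues
have density proportional to $h(z)\prod_{i<l}|z_i-z_l|^2$; see
\cite[Section 2.1]{KK}. This identifies the law of the arguments given the
moduli.

Integrating out the arguments, we find that the law of the moduli is
proportional to the symmetrization of $h(r)\prod_jr_j^{2j-1}dr_j$. By the
Jacobian of the decomposition $A=QR$, the latter measure is proportional to
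the law of $(R_{nn},\dots,R_{11})=(e^{Y_1/2},\dots,e^{Y_n/2})$. To finish,
take $\Phi$ continuous and let the singular values concentrate at those of
$T$.
\end{proof}

For $s,y\in\R$, define
$$F_j(s,y)=E\big[e^{sY_j}\one_{Y_j>y}\big]\big/Ee^{sY_j}.$$

\begin{lemma}\label{lem-neg}
(i) If $\phi_1,\dots,\phi_n\ge0$ are all nondecreasing, or all
nonincreasing, then $E\prod_j\phi_j(Y_j)\le\prod_jE\phi_j(Y_j)$.

\noindent(ii) $F_j(s,y)\le F_{j+1}(s-1,y)$ for all $s$, $y$ and $j<n$.
\end{lemma}
\begin{proof}
Both properties survive weak limits, so we take the $s_i$ distinct. We use
Baryshnikov's theorem \cite{Bar}: for a Haar conjugate of a Hermitian matrix
with simple spectrum, the eigenvalues of the upper left blocks are uniformly
distributed on the polytope of interlacing arrays with that spectrum as top
row. Take logarithms of the eigenvalues of $M_1,\dots,M_n$. We obtain an
interlacing array with top row $(\log s_i^2)$, whose $k$th row sums to
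$S_k$. Its density is proportional to $\exp\sum_kS_k=\exp\sum_jjY_j$.

For $t\in\R^n$, let $P_t$ be the law on the same polytope with density
proportional to $\exp\sum t_jY_j$. By Baryshnikov's theorem again, under
$P_0$ the vector $Y$ is the reversed diagonal of a Haar conjugate of
$\diag(\log s_i^2)$, and hence is exchangeable. So permuting $t$ permutes the
coordinates of $Y$. Further, the polytope is closed under coordinatewise
maxima and minima, and $P_t$ has a log-linear density on it. By the FKG
inequality \cite{KR}, increasing functions of the array are nonnegatively
correlated under $P_t$. Note that $Y_n=S_1$ is increasing and that
$Y_1=S_n-S_{n-1}$ is decreasing, because $S_n$ is fixed.

(ii) These remarks give
$\partial_{t_l}P_t(Y_j>y)=\Cov_t(Y_l,\one_{Y_j>y})\le0$ for $l\ne j$. The two
sides of (ii) are the values of $P_t(Y_j>y)$ at
$(t_j,t_{j+1})=(j+s,j+1)$ and at $(t_j,t_{j+1})=(j+s,j)$, with $t_l=l$ for
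the other indices.

(i) It suffices to show that $\phi_j(Y_j)$ and
$\Psi=\prod_{l>j}\phi_l(Y_l)$ are nonpositively correlated, for each $j<n$.
Equivalently, we consider $\phi_j(Y_1)$ and $\Psi$ under $P_t$, where $t$ is
$(1,\dots,n)$ with the entries $1$ and $j$ exchanged. Let $k=n-j$ and
condition on the rows $k,\dots,n$. The lower rows are then distributed as in
the matrix model, with $M_k$ a Haar conjugate of a diagonal matrix determined
by row $k$. Each pivot
$$\frac{\det M_l}{\det M_{l-1}}=\min\{v^*M_lv:v\in\C^l,\ v_l=1\},
\qquad l\le k,$$
is increasing in $M_k$ for the positive semidefinite order. So the
conditional expectation of $\Psi$ is a monotone function of row $k$, in the
same direction as the $\phi_l$. The variable $\phi_j(Y_1)$ is a function of
row $n-1$ that is monotone in the opposite direction. The FKG inequality
completes the proof.
\end{proof}

The law of a single $Y_j$ has a simple description. Gorin and Sun \cite{GS}
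expressed the same Laplace transform as a double contour integral, and
related $m_j$ to the $S$-transform in the limit. Let $\eta_1^0,\dots,\eta_n^0$
be independent logistic variables, $P(\eta_i^0\le y)=e^y/(1+e^y)$, independent
of $Y$. Put $\eta_i=\eta_i^0+\log s_i^2$, and write $\eta_{(j)}$ and
$\eta^0_{(j)}$ for the order statistics, in increasing order.

\begin{lemma}\label{lem-order}
The variables $Y_j+\eta_{(j)}^0$ and $\eta_{(j)}$ have the same law.
Moreover, $1\le Ee^{s(Y_j-m_j)}\le3$ for $|s|\le1/2$.
\end{lemma}
\begin{proof}
Let the numbers $a_i=s_i^2$ be distinct, and let $0<s<1$. By the
Harish-Chandra--Itzykson--Zuber formula, the Laplace transform of $Y$ under
$P_0$ is a constant times $\det[a_i^{t_k}]/\prod_{k<l}(t_l-t_k)$. By Cramer's
rule, it follows that $Ee^{sY_j}=\chi(s)\,\ell(a^{j-1+s})$. Here $\chi$ does
not depend on $T$, and $\ell(g)$ is the coefficient of $a^{j-1}$ in the
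polynomial of degree less than $n$ that interpolates $g$ at
$a_1,\dots,a_n$.

Let $\mathcal Q(u)=\prod_i(u+a_i)=\sum_kb_ku^k$. The interpolant of $1/(u+a)$
is $(\mathcal Q(u)-\mathcal Q(-a))/((u+a)\mathcal Q(u))$. Also, $a^j/(u+a)$
is $(-u)^j/(u+a)$ plus a monic polynomial of degree $j-1$. Hence
$$\ell\Big(\frac{a^j}{u+a}\Big)=1-\sum_{k\ge j}\frac{b_ku^k}{\mathcal Q(u)}
=P(\eta_{(j)}>\log u),$$
because the number $\mathcal N$ of $\eta_i$ below $\log u$ has law
$P(\mathcal N=k)=b_ku^k/\mathcal Q(u)$. Integrating with the help of
$a^{s-1}=\frac{\sin\pi s}\pi\int_0^\infty\frac{u^{s-1}du}{u+a}$, we see that
the ratio $Ee^{s\eta_{(j)}}/Ee^{sY_j}$ does not depend on $T$. Letting
$T\to I$ shows that it equals $Ee^{s\eta^0_{(j)}}$. This proves the first
claim.

The distribution function $F(y)=P(\mathcal N\ge j)$ of $\eta_{(j)}$, where
$u=e^y$, satisfies
$F'=\Cov(\mathcal N,\one_{\mathcal N\ge j})\ge F(1-F)$. So $\eta_{(j)}$ is
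distributed as a $1$-Lipschitz function of a logistic variable. With
$\eta'_{(j)}$ an independent copy, Jensen's inequality gives
$$Ee^{s(Y_j-m_j)}\le E\cosh s(\eta_{(j)}-\eta'_{(j)})
\le E\cosh s(\eta_1^0-\eta_2^0)=\Big(\frac{\pi s}{\sin\pi s}\Big)^2,$$
which is less than $3$ for $|s|\le1/2$.
\end{proof}

For a random variable $\xi$, write
$\mathcal J_y(\xi)=E(\xi-y)_+-(E\xi-y)_+$. This is the smaller of
$E(\xi-y)_+$ and $E(y-\xi)_+$.

\begin{lemma}\label{lem-tilt}
For all $s,y\in\R$,
\begin{align}
&\sum_j|F_j(s,y)-F_j(0,y)|\le18|s|,\label{eq-tilt}\\
&\sum_j\mathcal J_y(Y_j)\le18,\label{eq-J}\\
&\Big|\sum_j(m_j-y)_+-n\int(\log|z|^2-y)_+\,d\mu_T\Big|\le36.\label{eq-means}
\end{align}
\end{lemma}
\begin{proof}
Fix $y$ and drop it from the notation. Each $F_j$ is nondecreasing in $s$.
By Lemma \ref{lem-neg}(ii) and telescoping,
\begin{equation}\label{eq-tele}
\sum_j\big(F_j(s)-F_j(s-1)\big)\le1 .
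\end{equation}
This gives \eqref{eq-tilt} for $|s|\ge1/4$. Let $Y_j'$ be an independent
copy of $Y_j$, and consider the convex function
$$\mathcal B_j(s)=E\big[(Y_j-Y_j')\one_{Y_j'\le y<Y_j}\,
e^{s(Y_j+Y_j'-2m_j)}\big].$$
We have $F_j'=\mathcal B_j/(Ee^{s(Y_j-m_j)})^2$, so
$\mathcal B_j/9\le F_j'\le\mathcal B_j$ on $[-\frac12,\frac12]$ by Lemma
\ref{lem-order}. For $|s|\le1/4$, convexity gives
$$F_j'(s)\le2\int_{s-1/4}^{s+1/4}\mathcal B_j
\le18\big(F_j(\tfrac12)-F_j(-\tfrac12)\big).$$
By \eqref{eq-tele}, $\sum_jF_j'(s)\le18$ in this range, which completes the
proof of \eqref{eq-tilt}. The bound \eqref{eq-J} follows, because
$$F_j'(0)=E(Y_j-y)_+\,P(Y_j\le y)+E(y-Y_j)_+\,P(Y_j>y)\ge\mathcal J_y(Y_j).$$

Next we claim that $\sum_j\mathcal J_y(\eta_{(j)})\le18$. Enlarge $T$ by $k$
singular values tending to $0$ and $k$ tending to $\infty$. The order
statistic of rank $k+j$ of the enlarged family $\eta$ tends to $\eta_{(j)}$
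in $L^1$. That of the enlarged family $\eta^0$ tends to $0$ in $L^1$ as
$k\to\infty$. Since $\mathcal J_y$ is Lipschitz on $L^1$, the claim follows
from Lemma \ref{lem-order} and from \eqref{eq-J} for the enlarged matrix.

For integrable $g$ on $(0,n)$, put $\|g\|_*=\sup_x|\int_x^ng|$. If $g$ is
nondecreasing, then $\int_0^n(g-y)_+=\max_x\int_x^n(g-y)$ and
$\int_x^ng=\inf_y\{\int_0^n(g-y)_++(n-x)y\}$. So for nondecreasing $g$ and
$\tilde g$,
\begin{equation}\label{eq-dual}
\|g-\tilde g\|_*=\sup_y\Big|\int_0^n(g-y)_+-\int_0^n(\tilde g-y)_+\Big| .
\end{equation}
By \eqref{eq-ring} with $\Theta=L_T$, the function $\log u(p)$ is the
quantile function of the average of the laws of the $\eta_i$. The claim
therefore says that $\|\log u(x/n)-E\eta_{(\lceil x\rceil)}\|_*\le18$.
Subtract the same estimate for $T=I$, where $u(p)=p/(1-p)$. By Lemma
\ref{lem-order}, we get $\|\log r(x/n)^2-m_{\lceil x\rceil}\|_*\le36$. The
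$m_j$ are nondecreasing by Lemma \ref{lem-neg}(ii), so \eqref{eq-dual} gives
\eqref{eq-means}.
\end{proof}

\begin{proposition}\label{prop-rad}
For every $g\in C_c^\infty(\R)$,
$$\log E\exp\sum_j\big(g(Y_j)-Eg(Y_j)\big)\le18\int g'(y)^2dy .$$
\end{proposition}
\begin{proof}
For a Lipschitz function $G$ whose derivative has compact support, put
$\mathcal L(G)=\sum_j(\log Ee^{G(Y_j)}-EG(Y_j))$. We first show that
\begin{equation}\label{eq-mono}
\mathcal L(G)\le9\int G'^2\qquad\mbox{if $G$ is monotone.}
\end{equation}
Suppose that $G$ is nondecreasing, and let
$G_s(y)=\int_{-\infty}^y\min(G',s)$ for $s\ge0$. For almost every $s$,
$$\frac d{ds}\mathcal L(G_s)=\int_{\{G'>s\}}\sum_j
\Big(\frac{E[e^{G_s(Y_j)}\one_{Y_j>y}]}{Ee^{G_s(Y_j)}}-F_j(0,y)\Big)dy .$$
Since $sy-G_s(y)$ is nondecreasing, the fraction is at most $F_j(s,y)$. By
\eqref{eq-tilt}, the derivative is at most $18s\,|\{G'>s\}|$. Integration
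over $s$ gives \eqref{eq-mono}. The nonincreasing case is the same, with
$F_j(-s,y)$ as a lower bound for the fraction.

Now write $g=G_++G_-$, where $G_+'=\max(g',0)$ and $G_-'=\min(g',0)$. By the
Cauchy--Schwarz inequality and Lemma \ref{lem-neg}(i),
\begin{equation}\label{eq-split}
\log E\exp\sum_j\big(g(Y_j)-Eg(Y_j)\big)
\le\tfrac12\mathcal L(2G_+)+\tfrac12\mathcal L(2G_-).
\end{equation}
The proposition follows from \eqref{eq-mono}.
\end{proof}

\section{Proof of Theorem \ref{main}}
Both assertions pass to limits in $T$, so we assume that $T$ is invertible.
By Lemma \ref{lem-law}, $E\sum f(\lambda_j)=\sum Ef_0(Y_j)$.

For part a, we may take $f\in C_c^\infty(\C\setminus\{0\})$. Lemma
\ref{lem-law} gives
$$Ee^{X_f}=E\Big[\exp\Big(\sum_j\big(f_0(Y_j)-Ef_0(Y_j)\big)\Big)\
E_Y\exp\sum_j(f-f_0)(z_j)\Big].$$
By Proposition \ref{prop-ang}(i), the inner expectation is at most
$\exp(C\En(f-f_0))$ for every value of $Y$. By Proposition \ref{prop-rad},
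the first factor has mean at most $\exp(18\En(f_0))$. Since
$\En(f)=\En(f_0)+\En(f-f_0)$ by \eqref{eq-energy}, part a follows.

For part b, note that $f_0''=\frac14e^y\av{\Delta f}$. Hence
$\int|f_0''|\,dy\le\|\Delta f\|_1/4\pi$ and
$f_0(x)=f(0)+\int(x-y)_+f_0''(y)\,dy$. Therefore
$$E\sum_jf(\lambda_j)-n\int f\,d\mu_T
=\int f_0''(y)\Big(\sum_jE(Y_j-y)_+-n\int(\log|z|^2-y)_+d\mu_T\Big)dy .$$
By \eqref{eq-J} and \eqref{eq-means}, the bracket is at most $54$ in
absolute value, and $54/4\pi<5$. \qed

\section{Proof of Theorem \ref{thm-W}}
The quantities $\En(f)$ and $\|\Delta f\|_1$ are conformally invariant, so
we compute them on the sphere. Let $k=\lceil\sqrt n\,\rceil$. Let
$\mathcal H$ be the space of spherical polynomials of degree at most $k$,
and $\Pi$ the orthogonal projection onto it. We have
$\dim\mathcal H=(k+1)^2\le9n$. On $\mathcal H$, the eigenvalues of $-\Delta$
are at most $k(k+1)$.

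Let $\phi$ be $1$-Lipschitz. By Jackson's theorem on the sphere \cite{NS},
there is $p\in\mathcal H$ with $\|\phi-p\|_\infty\le C/k$. Writing
$p=\Pi\phi+\Pi(p-\phi)$, we find $\|\nabla p\|_2\le C$, and hence
$\|\Delta p\|_1\le Ck$. By Theorem \ref{main}b,
$$\Big|\int\phi\,d(L_A-\mu_T)\Big|\le\frac Ck+\frac{Ck}n+\frac{|X_p|}n .$$
Taking the supremum over $\phi$,
$$W_1(L_A,\mu_T)\le\frac C{\sqrt n}+\frac Cn\,\Xi,\qquad
\Xi=\sup\{X_p:p\in\mathcal H,\ \En(p)\le1\}.$$
Modulo constants, the set $\{p\in\mathcal H:\En(p)\le1\}$ is a Euclidean unit
ball. It has a $\frac12$-net of at most $5^{9n}$ points, and $\Xi$ is at most
twice the maximum over the net. Theorem \ref{main}a then gives
$$P(\Xi\ge s)\le5^{9n}\exp\Big(-\frac{s^2}{16C_1}\Big),$$
which proves the inequality. Almost sure convergence follows from the
Borel--Cantelli lemma and the continuity of $\Theta\mapsto\mu_\Theta$. \qed

\section{Proof of Proposition \ref{prop-count}}
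The measure $\mu_T$ has no atom at $0$, so $T$ is invertible. After a
dilation, $n\mu_T\le m$ and $B$ has radius $R$. Let $z_0$ be the center of
$B$, and let $B_r$ be the concentric disc of radius $r$. Theorem
\ref{main}b, applied to smooth majorants, gives
\begin{equation}\label{eq-EN}
EN(B_r)\le Cr^2,\qquad EN(B_{r+\delta}\setminus B_{r-\delta})\le Cr\delta
\qquad(1\le\delta\le r).
\end{equation}

\smallskip\noindent{\it The range $s\ge C_2R^2$.}
Here $C_2$ is a large constant. Then $EN(B)<s$, and only an upward deviation
is possible. Let $L=c\sqrt s\ge2R$, with $c$ so small that
$EN(B_L)\le s/2$. Let $f$ equal $1$ on $B$, vanish off $B_L$, and be harmonic
in between. Then $\En(f)=1/(2\log(L/R))$, and the deviation forces
$X_f\ge s/2$. By Theorem \ref{main}a, its probability is at most
$\exp(-cs^2\log(L/R))$.

\smallskip\noindent{\it The range $R/\epsilon\le s\le C_2R^2$.}
Here $\epsilon$ is a small constant, chosen after $C_2$. Put
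$\delta=\epsilon s/R\in[1,R/2]$. Choose $f_-\le\one_B\le f_+$ that agree off
$B_{R+\delta}\setminus B_{R-\delta}$, take values in $[0,1]$, and satisfy
$\En(f_\pm)\le CR/\delta$. By \eqref{eq-EN}, the means of their linear
statistics differ by at most $s/2$. The deviation forces $X_{f_+}\ge s/2$ or
$X_{f_-}\le-s/2$. Its probability is therefore at most
$2\exp(-cs^2\delta/R)\le2\exp(-c\epsilon s^3/R^2)$.

\smallskip\noindent{\it The range $s\le R/\epsilon$.}
It suffices to prove that
\begin{equation}\label{eq-perim}
\log Ee^{t(N(B)-EN(B))}\le Ct^2R,\qquad|t|\le1 .
\end{equation}
Write $\one_B=f+h$, where $\En(f)\le CR$ and
$|h|\le\one_{B_{R+1}\setminus B}$. Let $g$ and $\tilde g$ be the circular
averages of $\one_B$ and $\one_{B_{R+1}}$, so that
$\av{h^2}\le\tilde g-g$. Then $\one_B=g+(f-f_0)+(h-h_0)$. Condition on $Y$
and use the Cauchy--Schwarz inequality. Apply Proposition \ref{prop-ang}(i)
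to $2t(f-f_0)$, and Proposition \ref{prop-ang}(ii) to
$e^{2th}/\av{e^{2th}}$ on each circle. Since
$\av{e^{2t(h-h_0)}}\le\exp(Ct^2\av{h^2})$, we obtain
$$Ee^{tN(B)}\le e^{Ct^2R}\,E\exp\sum_jG(Y_j),\qquad
G=tg+Ct^2(\tilde g-g).$$
By \eqref{eq-EN}, $\sum_jEG(Y_j)\le tEN(B)+Ct^2R$.

Let $\rho=|z_0|+R+1$. The functions $g$ and $\tilde g$ are unimodal, bounded
by $CR/\rho$, and zero for $y>2\log\rho$. So $G$ is a sum of two monotone
functions that are constant for $y>2\log\rho$ and have oscillation at most
$v=C|t|R/\rho\le C$. For such a function $G_\pm$,
$$\mathcal L(2G_\pm)\le C\sum_j\Var G_\pm(Y_j)\le Cv^2\sup_{y\le2\log\rho}
\sum_j\min\big(P(Y_j\le y),P(Y_j\ge y)\big).$$
The second inequality comes from writing $G_\pm$ as a mixture of step
functions. Let $\delta=1/\rho$. By Markov's inequality and \eqref{eq-J} at
$y\pm\delta$, the indices with $|m_j-y|>\delta$ contribute at most
$36/\delta$ to the last sum. To count the others, take the second difference
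of \eqref{eq-means} with step $2\delta$:
$$\#\{j:|m_j-y|\le\delta\}
\le2n\mu_T\big(|\log|z|^2-y|\le2\delta\big)+C/\delta\le C\rho .$$
Thus $\mathcal L(2G_\pm)\le Ct^2R^2/\rho\le Ct^2R$. The inequality
\eqref{eq-split}, which holds for any sum of two bounded monotone functions,
now gives \eqref{eq-perim}. \qed

\section{Proof of Proposition \ref{prop-sharp}}
Part a of Theorem \ref{main} implies that $\Var X_f\le2C_1\En(f)$. Take
$n=2k$ and $T=\diag(LI_k,L^{-1}I_k)$. The eigenvalues are distributed as
those of $UT$. Let $U_{11}$ and $U_{22}$ be the diagonal $k\times k$ blocks
of $U$. As $L\to\infty$, the $k$ largest eigenvalues, divided by $L$,
converge to the eigenvalues of $U_{11}$. The inverses of the $k$ smallest,
divided by $L$, converge to those of $U_{22}^*$.

Fix $\epsilon>0$ and let $\ell=(1+\epsilon)\log k$. Let $\phi(y)$ be the
point of $[-\ell,0]$ nearest to $y$, and put $f(z)=\phi(|y|-2\log L)$. For
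large $L$ we have $\En(f)=2\ell$. Since $|\det U_{11}|=|\det U_{22}|$, the
limit of $\sum f(\lambda_j)$ as $L\to\infty$ equals $2\log|\det U_{11}|^2$,
unless one of the two blocks has an eigenvalue of squared modulus below
$e^{-\ell}$.

The squared moduli of the eigenvalues of each block are distributed as
independent ${\rm Beta}(j,k)$ variables, $1\le j\le k$; this follows from the
density in \cite{ZS} by Kostlan's argument \cite{Kos}. The expected number of
them below $x$ is at most $kx/(1-x)$, so the exceptional event has
probability $O(k^{-\epsilon})$. The logarithms have variances
$\sum_{l=j}^{j+k-1}l^{-2}$, whose sum is asymptotic to $\log k$, and they
satisfy Lyapunov's condition. So $\log|\det U_{11}|^2$, centered and divided
by $\sqrt{\log k}$, is asymptotically standard normal. By Fatou's lemma,
$4\le2C_1\cdot2(1+\epsilon)$. Hence $C_1\ge1$.

For the orthogonal group, take $n$ odd and $T=I$. Then $1$ is an eigenvalue
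of $A$ with probability $1/2$, and is almost surely simple when it occurs.
There are functions $f\in\DD$ with $0\le f\le f(1)=1$ whose supports shrink
to $\{1\}$ and whose energies tend to $0$. Along such a sequence,
$\Var X_f\to1/4$. \qed

\end{document}
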